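\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\F{\mathbb F}\def\Fb{\overline{\mathbb F}}
\def\A{\mathbb A}\def\R{\mathbb R}\def\O{\mathcal O}
\def\dv{\operatorname{div}}

\title{The $t$-wise independence of MiMC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the block cipher MiMC over $\F_q$, with independent round keys, is almost $t$-wise independent after $O_\delta(t)$ rounds when $t\leq(1-\delta)\log_3q$ and $q$ is large. Liu, Tessaro and Vaikuntanathan had treated $t=2$. For fixed $t$ and large $q$ already $t$ rounds suffice, which is within one of the least possible number. The same holds when the cube is replaced by any nonlinear permutation polynomial of degree prime to $q$. We realize the transition matrix of one round as a matrix of intersection numbers on a surface defined by means of the Frobenius map, and apply the Hodge index theorem. The bounds are explicit: over $\F_{2^{129}}$ the prescribed $82$ rounds are within $2^{-200}$ of $38$-wise independence.
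\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\F$ be a finite field with $q$ elements and characteristic $p$. Let $f\in\F[X]$ be a polynomial of degree $d\geq2$ which permutes $\F$. The key-alternating cipher with $r$ rounds attached to $f$ is the family of permutations
\begin{equation}\label{cipher}
E_k(x)=k_r+f(k_{r-1}+\dots+f(k_1+f(k_0+x))\dots),\qquad k\in\F^{r+1}.
\end{equation}
For $f=X^3$ this is the cipher MiMC of Albrecht, Grassi, Rechberger, Roy and Tiessen \cite{mimc}, who prescribe $r=\lceil\log_3q\rceil$. As in \cite{ltv}, we disregard the key schedule and take $k$ to be uniformly distributed.

Let $\Omega_t$ be the set of $t$-tuples of distinct elements of $\F$. A random permutation $E$ is called \emph{$\varepsilon$-almost $t$-wise independent} if, for every $x\in\Omega_t$, the law of $(E(x_1),\dots,E(x_t))$ has total variation distance at most $\varepsilon$ from the uniform law on $\Omega_t$. Liu, Tessaro and Vaikuntanathan \cite{ltv} began a program of proving this property for ciphers with a concrete nonlinear part. For MiMC it asks the following.

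\begin{prob}\label{problem}
Is MiMC almost $t$-wise independent for $t>2$, and after how many rounds?
\end{prob}

The case $t=2$ is proved in \cite{ltv}. It is also shown there that $t+o(t)$ rounds suffice for most choices of the round permutations, by an argument which does not exhibit a choice. Liu, Pelecanos, Tessaro and Vaikuntanathan \cite{lptv} handle large $t$ for substitution-permutation networks with random secret S-boxes. There are further results for circuits of random gates \cite{bh,ghko}, and spectral gaps on tuples for polynomial automorphisms in three or more variables \cite{ck}. Random walks of a single point which use a fixed rational function are studied in \cite{he}. None of these covers Problem \ref{problem}, in which the nonlinear map is fixed, acts on the whole block, and is not birational. We know of no earlier solution, even for $t=3$.

We obtain three results, all under the assumption $p\nmid d$. Put
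\begin{equation}\label{lambda}
\lambda_t=(d-1)\sqrt{\frac{(t-1)\,d^{\,t-1}}{q}}.
\end{equation}
The first is that one round, acting on the functions of mean zero on $\Omega_t$, has norm at most $\lambda_t$. Hence \eqref{cipher} is $\frac12q^{(t-1)/2}\lambda_t^r$-almost $t$-wise independent (Theorem \ref{main}).

The second concerns the number of rounds (Corollary \ref{rounds}). For fixed $d$ and $t$, the error after $t$ rounds is $O(q^{-1/2})$, while after $t-2$ rounds it tends to $1$. A number of rounds linear in $t$ suffices up to $t=(1-\delta)\log_dq$. This answers Problem \ref{problem} in that range. It includes all fixed $t$, and the $\lceil\log_3q\rceil$ rounds of MiMC have too few keys for any $t>\lceil\log_3q\rceil+1$. We prove nothing for $t$ beyond $\log_dq+1$ with additional rounds; in particular the case where $t$ is a power of $q$ stays open.

The third is an extension to substitution-permutation networks with S-box $f$ or $f^{-1}$. It is given in Section \ref{examples}, together with numerical values.

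The proof studies the surface
$$f(x_1^q+a)-f(x_1)=\dots=f(x_t^q+a)-f(x_t)=b.$$
Over the axis $b=0$ it contains a curve for every orbit of the translations applied before $f$. Over the axis $a=0$ it contains a curve for every orbit of the translations applied after $f$. The two families meet exactly in the points of $\Omega_t$. Once the part of the surface with distinct $x_i$ is known to be irreducible, the Hodge index theorem bounds the second singular value of the incidence matrix by the self-intersections.

The use of the index theorem together with Frobenius goes back to the proof of the Riemann hypothesis for curves by Weil, Mattuck--Tate and Grothendieck \cite{groth}. The surface is modelled on the varieties of Deligne and Lusztig \cite{dl}. That an adjacency operator can occur as an intersection matrix is familiar from Hilbert modular surfaces modulo $p$, where supersingular curves meet according to a Hecke operator \cite{tx}.

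\section{Operations on Tuples}
In this section we reduce the problem to the signature of a quadratic form. Functions are real valued and norms are taken with respect to counting measure. Maps of $\F$ are applied to tuples entry by entry. We write $\Omega=\Omega_t$.

\subsection{The transition operator}
For a function $h$ on $\Omega$ put
$$(Ph)(x)=\frac1q\sum_{c\in\F}h(x+c),\qquad(Rh)(x)=h(f(x)),\qquad W=PRP.$$
The operator $P$ is an orthogonal projection and $R$ is an isometry. Let $U$ be the orthogonal projection onto the constants. We have $WU=UW=U$. For $r\geq1$ the entry of $W^r=P(RP)^r$ at $(x,y)$ is $\Pr[E_k(x)=y]$.

\begin{lem}\label{mixing}
Suppose that $\|W-U\|\leq\lambda$ and $r\geq1$. Then \eqref{cipher} is $\frac12q^{(t-1)/2}\lambda^r$-almost $t$-wise independent, and for all $x,y\in\Omega$
$$\bigl|\,|\Omega|\Pr[E_k(x)=y]-1\bigr|\leq q^{t-1}\lambda^r.$$
\end{lem}
\begin{proof}
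We have $W^r-U=P(W-U)^rP$. The indicator function $1_x$ of a point satisfies $\|P1_x\|=q^{-1/2}$. So every row of $W^r-U$ has norm at most $q^{-1/2}\lambda^r$, and every entry has absolute value at most $q^{-1}\lambda^r$. Now use $|\Omega|\leq q^t$ and, for the first assertion, the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Reduction modulo translations}
Let $V=\Omega/\F$ be the set of orbits under translation, and write $[x]$ for the orbit of $x$. For $u,w\in V$ put
$$N_{uw}=|\{x\in\Omega:[x]=u,\ [f(x)]=w\}|.$$
Since $f$ permutes $\F$, all rows and columns of $N$ have sum $q$.

\begin{lem}\label{signature}
Let $m,n>0$. Suppose that the quadratic form
$$Q(\alpha,\beta)=-m\|\alpha\|^2+2\langle\alpha,N\beta\rangle-n\|\beta\|^2$$
on $\R^V\oplus\R^V$ is not positive definite on any plane. Then $\|W-U\|\leq\sqrt{mn}/q$.
\end{lem}
\begin{proof}
The operator $W$ vanishes on the kernel of $P$, and on the image of $P$ it is $N/q$. Hence $s=q\|W-U\|$ is the norm of $N$ on the vectors of sum zero, and $s\leq q$. Choose unit vectors $\alpha,\beta$ of sum zero with $\langle\alpha,N\beta\rangle=s$, and let $e$ be a constant unit vector. The vectors $(\alpha/\sqrt m,\beta/\sqrt n)$ and $(e/\sqrt m,e/\sqrt n)$ are orthogonal for $Q$. The values of $Q$ on them are $2s/\sqrt{mn}-2$ and $2q/\sqrt{mn}-2$. If $s>\sqrt{mn}$, both are positive.
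\end{proof}

\section{A Proposition on the Galois Group}\label{galois}
Until the main theorem we assume that $p\nmid d$, $q\geq3$ and $2\leq t\leq q$. A quadratic polynomial does not permute a field of odd order, so $d\geq3$. Multiplying $f$ by a nonzero constant only permutes the columns of $N$, so we may take
$$f=X^d+c_1X^{d-1}+\dots+c_d.$$
Let $\Fb$ be an algebraic closure of $\F$, let $a,b$ be indeterminates, and put
$$\phi(X)=f(X^q+a)-f(X).$$
This is a monic polynomial of degree $dq$ with derivative $\phi'=-f'\neq0$. Thus $\phi(X)-b$ is irreducible and separable over $\Fb(a,b)$. We determine its Galois group $G$, viewed as a permutation group on the $dq$ roots.

\subsection{Primitivity}
\begin{lem}\label{primitive}
The group $G$ is primitive.
\end{lem}
\begin{proof}
Put $K=\Fb(a)$. If $G$ is imprimitive, there is a field strictly between $K(\phi)$ and $K(X)$. By L\"uroth's theorem it is $K(h)$, and we may choose $h$ with a pole at $X=\infty$. As this is the only pole of $\phi$, we get $\phi=g(h)$ with polynomials $g,h\in K[X]$ of degree at least $2$. We may take both to be monic.

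Let $\partial$ denote differentiation of the coefficients with respect to $a$. The chain rule gives
$$g'(h)h'=-f'(X),\qquad(\partial g)(h)+g'(h)\,\partial h=f'(X^q+a).$$
By the first equation $h'\neq0$ and $\deg g'(h)\leq d-1$. Also $\deg\partial h<\deg h\leq dq/2$. Therefore
$$\deg\bigl(g'(h)\,\partial h\bigr)\leq d-2+dq/2<q(d-1),$$
where the last step is $(d-2)(q-2)>0$. By the second equation $(\partial g)(h)$ has degree $q(d-1)$. So $\deg h$ divides both $q(d-1)$ and $qd$. It follows that $\deg h$ divides $q$ and that $d$ divides $\deg g$.

Since $p\nmid d$, a monic polynomial $A$ of degree $dl$ has a unique approximate $d$-th root, that is, a monic $B$ of degree $l$ with $\deg(A-B^d)<(d-1)l$. Indeed this condition determines the coefficients of $B$ one after the other. If $B$ is the approximate root of $g$, then $B(h)$ is that of $\phi$. On the other hand $\phi-(X^q+a+c_1/d)^d$ has degree at most $\max(q(d-2),d)<q(d-1)$. Hence
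$$B(h)=X^q+a+c_1/d.$$
The right side has just one zero in an algebraic closure of $K$. So $h$ differs by a constant from a power of a linear polynomial. Its degree is divisible by $p$, and we reach the contradiction $h'=0$.
\end{proof}

\subsection{Ramification}
For a zero $c\in\Fb$ of $f'$ put
$$b_c(a)=\phi(c)=f(c^q+a)-f(c).$$
This is a monic polynomial of degree $d$ in $a$, and the coefficient of $a^{d-1}$ is $dc^q+c_1$. In particular
\begin{equation}\label{distinct}
b_c\neq b_{c'}\quad\text{for }c\neq c'.
\end{equation}
We use the following theorem of Marggraff \cite[Theorem 13.5]{wielandt}. Suppose that a primitive group of degree $n$ has a subgroup which is transitive on $e$ points and fixes the others, where $1<e<n/2$. Then the group contains the alternating group.

\begin{prop}\label{alternating}
The group $G$ contains the alternating group of degree $dq$. In particular it is $t$-transitive.
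\end{prop}
\begin{proof}
As $f'$ has degree $d-1$, it has a zero $c$. By \eqref{distinct}, $c$ is the only multiple zero of $\phi(X)-b_c$. Its multiplicity $e$ satisfies $2\leq e\leq d$, because $(X-c)^{e-1}$ divides $f'$.

Let $\overline K$ be an algebraic closure of $\Fb(a)$ and consider the extension $\overline K((b-b_c))$ of $\Fb(a,b)$. By Hensel's lemma, $\phi(X)-b$ splits over it into $dq-e$ linear factors and one factor which reduces to $(X-c)^e$. The latter is an Eisenstein polynomial in $X-c$, since $\phi(c)-b$ is a uniformizer. So the Galois group over this extension is a subgroup of $G$ which is transitive on $e$ roots and fixes the others. As $e\leq d<dq/2$, Lemma \ref{primitive} and Marggraff's theorem apply. The last assertion follows from $t\leq q\leq dq-2$.
\end{proof}

\section{A Proposition on Intersection Numbers}
We now construct a surface on which $N$ is a matrix of intersection numbers. Varieties are taken over $\Fb$. The facts needed about normal surfaces are collected in Appendix \ref{appendix}.

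\subsection{The surface}\label{surface}
Let $S^+\subset\A^{t+2}$ be defined by the equations
\begin{equation}\label{equations}
f(x_i^q+a)-f(x_i)=b\qquad(1\leq i\leq t),
\end{equation}
and let $S^\circ$ be the open part where the $x_i$ are distinct. The scheme $S^+$ is finite and flat over the plane $\A^2$ with coordinates $a,b$. It is \'etale away from the curves $b=b_c(a)$. Over the complement of these curves, $S^\circ$ is both open and closed in $S^+$.

\begin{lem}
The surface $S^\circ$ is integral and normal.
\end{lem}
\begin{proof}
Its generic fibre over $\A^2$ is the spectrum of a field by Proposition \ref{alternating}. By flatness $S^\circ$ is integral. The $i$-th equation has partial derivative $-f'(x_i)$ with respect to $x_i$ and is linear in $b$. So $S^\circ$ is smooth wherever at most one $x_i$ is a zero of $f'$. By \eqref{distinct} this leaves out finitely many points. Being a local complete intersection, $S^\circ$ is normal by Serre's criterion.
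\end{proof}

Let $Y$ be the projective toric surface whose fan has the rays spanned by
$$(1,0),\qquad(0,1),\qquad(-q,1-d),\qquad(d-1,-d),$$
listed in cyclic order. The first two span the cone of $\A^2$. The corresponding divisors $D_a$ and $D_b$ are the closures of the axes $a=0$ and $b=0$. They are $\mathbb Q$-Cartier and meet only at the origin, where they cross transversally. Each has one point outside $\A^2$, which we call $\infty_a$ and $\infty_b$. Reading off the dual cones, we see that
\begin{equation}\label{monomials}
\begin{aligned}
&b^{-1}\text{ and }a^db^{d-1}\text{ are regular and vanish at }\infty_a,\\
&a^{-1}\text{ and }a^{1-d}b^q\text{ are regular and vanish at }\infty_b.
\end{aligned}
\end{equation}
In a neighbourhood of $D_a$ the divisor of $a^db^{d-1}$ is $dD_a+(d-1)D_b$. In a neighbourhood of $D_b$ the divisor of $a^{1-d}b^q$ is $(1-d)D_a+qD_b$. Hence
\begin{equation}\label{toric}
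D_a^2=-\frac{d-1}d,\qquad D_b^2=\frac{d-1}q.
\end{equation}

Let $\pi:S\to Y$ be the normalization of $Y$ in the function field of $S^\circ$. Then $S$ is an integral normal projective surface and $\pi$ is finite. The open set $\pi^{-1}(\A^2)$ is the normalization of the closure of $S^\circ$ in $S^+$. So the $x_i$ are regular on it, and the part where they are distinct is $S^\circ$. No curve $b=b_c(a)$ is an axis. Therefore $\pi^*D_a$ and $\pi^*D_b$ are reduced, and their generic points lie in $S^\circ$.

\subsection{Two families of curves}
We put
$$y_i=f(x_i),\qquad z_i=x_i^q+a,\qquad g_i=\frac{f(z_i)-f(x_i)}{z_i-x_i}.$$
Here $g_i$ is a polynomial in $x_i$ and $z_i$, and $(z_i-x_i)g_i=b$.

Where $a=0$, the equations \eqref{equations} become $y_i^q-y_i=b$, because $f$ has coefficients in $\F$. Thus on each component of $\pi^*D_a$ the differences $y_i-y_j$ are constants in $\F$. They determine an element of $\F^t/\F$, which we call the type of the component. For $w\in V$ let $C_w$ be the sum of the components of type $w$. If $w=[\eta]$, then the points of $C_w$ above $(0,b)$ are the solutions of
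$$\sigma^q-\sigma=b,\qquad f(x_i)=\eta_i+\sigma\quad(1\leq i\leq t).$$
Counting them for general $b$ gives $\pi_*C_w=qd^tD_a$.

For $u=[\xi]\in V$ let $L_u$ be the closure in $S$ of the affine line
\begin{equation}\label{line}
x_i=\xi_i+\tau,\qquad a=\tau-\tau^q,\qquad b=0.
\end{equation}
This line is finite of degree $q$ over the axis $b=0$. So it is closed in $\pi^{-1}(\A^2)$, and $\pi_*L_u=qD_b$. The identity
\begin{equation}\label{difference}
(x_i-x_j)^q-(x_i-x_j)=(z_i-x_i)-(z_j-x_j)
\end{equation}
shows that the $L_u$ are exactly the components of $\pi^*D_b$ on which $z_i=x_i$ for all $i$. Hence
$$\pi^*D_b=\sum_{u\in V}L_u+Z,$$
where $Z$ is reduced and some $g_i$ vanishes on each of its components.

The fan was chosen so that these curves stay apart at infinity.

\begin{lem}\label{infinity}
\begin{itemize}
\item[(i)] Components of $\pi^*D_a$ of different types do not meet.
\item[(ii)] The curves $L_u$ are disjoint, and they meet $Z$ only above $\A^2$.
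\end{itemize}
\end{lem}
\begin{proof}
Above $\A^2$ the functions $y_i-y_j$ and $x_i-x_j$ are regular, and they separate the types and the curves $L_u$ respectively. It remains to consider a point $s$ above $\infty_a$ or $\infty_b$. The normal local ring $\O_s$ is the intersection of the valuation rings of the function field which dominate it. Let $\nu$ be the valuation of any such ring, with values in a divisible ordered group. Note that $\nu(f(h))=d\nu(h)$ if $\nu(h)<0$, and $\nu(f(h))\geq0$ otherwise.

(i) Let $\pi(s)=\infty_a$ and put $\beta=\nu(b)/(dq)$. By \eqref{monomials},
$$\beta<0,\qquad\nu(a)>-(d-1)q\beta>0.$$
Since $\nu(b)<0$, equation \eqref{equations} forces $\nu(x_i)<0$. Then $\nu(z_i)=q\nu(x_i)$ and $\nu(b)=dq\,\nu(x_i)$, so $\nu(x_i)=\beta$. The function $\epsilon_i=f(x_i^q+a)-f(x_i^q)$ is a linear combination of monomials $a^jx_i^{ql}$ with $j\geq1$ and $l\leq d-1$. All of them have positive valuation, so $\epsilon_i\in\O_s$. From $y_i^q-y_i=b-\epsilon_i$ we get
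$$(y_i-y_j)^q-(y_i-y_j)=\epsilon_j-\epsilon_i.$$
By normality $y_i-y_j\in\O_s$. The values of these functions at $s$ determine the type of every component through $s$.

(ii) Let $\pi(s)=\infty_b$ and put $\alpha=\nu(a)/q$. By \eqref{monomials},
$$\alpha<0,\qquad\nu(b)>(d-1)\alpha>d\alpha.$$
Consider the equation $f(z_i)=f(x_i)+b$. If $\nu(x_i)>\alpha$, its left side has valuation $dq\alpha$ and its right side has valuation greater than $d\alpha$. If $\nu(x_i)<\alpha$, the two sides have valuations $dq\,\nu(x_i)$ and $d\,\nu(x_i)$. Both cases are impossible. So $\nu(x_i)=\alpha$, and the same equation gives $\nu(z_i)=\alpha$. It follows that
$$1/x_i,\qquad z_i/x_i,\qquad b/x_i^{d-1}$$
belong to $\O_s$, and that $1/x_i$ vanishes at $s$.

Suppose now that $s\in L_u$. Then $z_i/x_i$ has the value $1$ at $s$. The function $g_i/x_i^{d-1}$ is a polynomial in $z_i/x_i$ and $1/x_i$, and its value at $s$ is $d$. So it is a unit of $\O_s$. At the generic point of a component of $\pi^*D_b$ through $s$, both $x_i$ and $1/x_i$ are regular, and hence $g_i$ is a unit. This proves $s\notin Z$. Moreover
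$$z_i-x_i=\frac{b/x_i^{d-1}}{g_i/x_i^{d-1}}\in\O_s.$$
By \eqref{difference} and normality, $x_i-x_j\in\O_s$. The values of these functions at $s$ determine $u$.
\end{proof}

\begin{prop}\label{numbers}
For $u,w\in V$ we have
$$L_u\cdot C_w=N_{uw},\qquad C_w^2=-q(d-1)d^{\,t-1},\qquad L_u^2\geq-(t-1)(d-1).$$
Moreover $L_u\cdot L_{u'}=0$ for $u\neq u'$, and $C_w\cdot C_{w'}=0$ for $w\neq w'$.
\end{prop}
\begin{proof}
The last sentence follows from Lemma \ref{infinity}.

The curves $L_u$ and $C_w$ can meet only above the origin. On the line \eqref{line} the function $a$ has simple zeros at the points $\tau\in\F$, that is, at the tuples $x\in\Omega$ with $[x]=u$. Such a point lies on $C_w$ if and only if $[f(x)]=w$. In that case $C_w=\dv(a)$ near the point. This gives the first formula.

By Lemma \ref{infinity}(i), the projection formula and \eqref{toric},
$$C_w^2=C_w\cdot\pi^*D_a=qd^tD_a^2=-q(d-1)d^{\,t-1}.$$
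In the same way
$$L_u^2+L_u\cdot Z=L_u\cdot\pi^*D_b=qD_b^2=d-1.$$
By Lemma \ref{infinity}(ii), only points above $\A^2$ contribute to $L_u\cdot Z$. There $Z\leq\dv(g_1\cdots g_t)$. The restriction of $g_1\cdots g_t$ to the line \eqref{line} is $\prod_if'(\xi_i+\tau)$, a nonzero polynomial of degree $t(d-1)$. By Lemma \ref{local} we have $L_u\cdot Z\leq t(d-1)$, which gives the inequality for $L_u^2$.
\end{proof}

\subsection{Main theorem}
\begin{thm}\label{main}
Let $f\in\F[X]$ be a permutation polynomial of degree $d\geq2$ with $p\nmid d$. Let $1\leq t\leq q$ and define $\lambda_t$ by \eqref{lambda}. Then
$$\|W-U\|\leq\lambda_t.$$
For every $r\geq1$ the cipher \eqref{cipher} is $\frac12q^{(t-1)/2}\lambda_t^r$-almost $t$-wise independent, and for all $x,y\in\Omega_t$
\begin{equation}\label{pointwise}
\bigl|\,|\Omega_t|\Pr[E_k(x)=y]-1\bigr|\leq q^{t-1}\lambda_t^r.
\end{equation}
\end{thm}
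\begin{proof}
By Lemma \ref{mixing} it is enough to bound the norm. If $t=1$ then $W=U$, and if $t=q=2$ then $\lambda_t>1$. So the assumptions of Section \ref{galois} may be made. Let $Q$ be the form of Lemma \ref{signature} with
$$m=(t-1)(d-1),\qquad n=q(d-1)d^{\,t-1}.$$
Proposition \ref{numbers} gives
$$\Bigl(\sum_u\alpha_uL_u+\sum_w\beta_wC_w\Bigr)^2\geq Q(\alpha,\beta)\qquad(\alpha,\beta\in\R^V).$$
If $Q$ were positive definite on a plane, the intersection form of $S$ would be so too, contrary to Lemma \ref{hodge}. Hence $\|W-U\|\leq\sqrt{mn}/q=\lambda_t$.
\end{proof}

\begin{cor}\label{rounds}
Keep these assumptions and let $t\geq2$.
\begin{itemize}
\item[(i)] With $r=t$ rounds, the cipher is $\frac12d^{\,t^2}q^{-1/2}$-almost $t$-wise independent.
\item[(ii)] Let $0<\delta,\varepsilon<1$ and $(t-1)(d-1)^2d^{\,t-1}\leq q^{1-\delta}$. Then the cipher is $\varepsilon$-almost $t$-wise independent for
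$$r\geq\delta^{-1}\bigl(t-1+2\log_q(1/\varepsilon)\bigr).$$
\item[(iii)] If $r\leq t-2$ and $t^2\leq q$, the cipher is not $\varepsilon$-almost $t$-wise independent for any $\varepsilon<1-2/q$.
\end{itemize}
\end{cor}
\begin{proof}
For (i) use $\lambda_t\leq d^{\,t}q^{-1/2}$, and for (ii) use $\lambda_t\leq q^{-\delta/2}$. In (iii) the tuple $E_k(x)$ takes at most $q^{t-1}$ values, whereas $|\Omega_t|\geq q^t(1-\binom t2/q)\geq q^t/2$.
\end{proof}

For fixed $d$, large $q$ and $t\leq(1-\delta)\log_dq$, part (ii) applies with $\delta/2$ in place of $\delta$. So $O_\delta(t)$ rounds give the error $q^{-t}$.

\begin{rem}\label{adaptive}
The bound \eqref{pointwise} also controls an adversary who makes $t$ adaptive queries to the cipher and its inverse. We may assume that the adversary is deterministic and makes no query whose answer it already knows. Each possible transcript then occurs with probability $\Pr[E_k(x)=y]$ for some $x,y\in\Omega_t$, and with probability $1/|\Omega_t|$ for a uniform permutation. So the distinguishing advantage is at most $q^{t-1}\lambda_t^r$.
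\end{rem}

\begin{rem}
The factor $d^{\,t-1}$, which confines us to logarithmic $t$, comes from the degree of $C_w$. It reflects the fact that $f$ is $d$-to-one over $\Fb$, although it is bijective on $\F$.
\end{rem}

\section{Examples of Almost Independent Ciphers}\label{examples}
\subsection{The parameters of MiMC}
Take $q=2^{129}$, $f=X^3$ and $r=82$, as in \cite{mimc}. Then $\lambda_{38}<2^{-31.57}$ and $\lambda_{26}<2^{-41.36}$. By Theorem \ref{main}, the cipher with independent round keys is $2^{-200}$-almost $38$-wise independent. By Remark \ref{adaptive}, an adversary with $26$ adaptive queries in either direction has advantage less than $2^{-160}$.

For a prime $q>2^{253}$ with $q\not\equiv1\pmod5$, take $f=X^5$ and $r=110$. The bound of the theorem for $t=53$ decreases with $q$, and at $q=2^{253}$ formula \eqref{lambda} gives $\lambda_{53}<2^{-61.27}$. So this cipher is $2^{-160}$-almost $53$-wise independent.

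\subsection{Substitution-permutation networks}
Let $M\in GL_n(\F)$ have no zero entry. Consider the cipher on $\F^n$ in which each round adds a key, applies $f$ or $f^{-1}$ to every coordinate, and then applies $M$. One more key is added at the end. The keys are independent and uniform in $\F^n$, and the choice between $f$ and $f^{-1}$ may depend on the round. The design Rescue \cite{rescue} has this shape. Almost $t$-wise independence is defined as before, with the set $\Omega'$ of $t$-tuples of distinct vectors in place of $\Omega_t$. We compare this cipher with the one with random S-boxes studied in \cite{lptv}.

\begin{thm}
Let $f$ and $t$ be as in Theorem \ref{main}, and put $\theta=n\binom t2/(q-1)$. After $2s$ rounds this cipher is $\varepsilon$-almost $t$-wise independent, where
$$\varepsilon=\tfrac12q^{nt/2}\bigl(2\lambda_t+2\sqrt\theta\bigr)^s.$$
\end{thm}
\begin{proof}
We may assume $\theta<1$. Define $W$ on all functions on $\F^t$ by the same formula as before, and let $\Pi$ be the average over all permutations of $\F$. Sorted by their pattern of equal entries, the tuples form copies of the sets $\Omega_l$ with $l\leq t$. Theorem \ref{main} therefore gives $\|W-\Pi\|\leq\lambda_t$. Replacing $f$ by $f^{-1}$ replaces $W$ by its adjoint, which changes none of the estimates below.

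Let $A$ and $B$ be the restrictions of $W^{\otimes n}$ and $\Pi^{\otimes n}$ to functions on $\Omega'$. The contraction $W$ is the identity on the image of $\Pi$ and preserves its kernel. Decomposing each tensor factor accordingly gives $\|A-B\|\leq\lambda_t$. Since $M$ normalizes the translations, two rounds have the transition operator $AMAM$.

Consider $BMB$, starting from any tuple in $\Omega'$. Two vectors of the tuple differ in some coordinate. After the first $B$, their difference in that coordinate is uniform in $\F^\times$ and independent of the other coordinates. After $M$ they therefore agree in a given coordinate with probability at most $1/(q-1)$. So with probability at least $1-\theta$ the tuple lies in $(\Omega_t)^n$, and the second $B$ then makes it uniform on this set.

Thus every row of $BMB$ dominates $1-\theta$ times the uniform law on $(\Omega_t)^n$. So does the average of the rows, which is the uniform law on $\Omega'$. Let $U'$ be the projection onto the constants. The rows of $BMB-U'$ have $\ell^1$-norm at most $2\theta$, and its columns have $\ell^1$-norm at most $2$. Schur's test gives $\|BMB-U'\|\leq2\sqrt\theta$, whence
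$$\|AMAM-U'\|\leq2\lambda_t+2\sqrt\theta.$$
The theorem follows from the Cauchy--Schwarz inequality and $|\Omega'|\leq q^{nt}$.
\end{proof}

\appendix
\section{Intersection numbers on normal surfaces}\label{appendix}
Let $S$ be an integral normal projective surface over an algebraically closed field, and let $\rho:\tilde S\to S$ be a resolution. We recall the construction of Mumford \cite[II(b)]{mumford}; see also \cite[Examples 7.1.16 and 8.3.11]{fulton}.

For a Weil divisor $D$, let $\rho^*D$ be its strict transform plus the unique rational combination of exceptional curves which makes the sum orthogonal to every exceptional curve. This operation is linear and local on $S$. It preserves effectivity, and it is the usual pull-back wherever $D$ is $\mathbb Q$-Cartier. One sets $D\cdot D'=\rho^*D\cdot\rho^*D'$. Disjoint divisors have intersection number zero. If $\pi:S\to Y$ is a finite surjection of surfaces and $D$ is $\mathbb Q$-Cartier on $Y$, the projection formula $\pi^*D\cdot D'=D\cdot\pi_*D'$ holds.

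\begin{lem}\label{local}
Let $L$ be an irreducible curve and $Z$ an effective divisor not containing $L$. Let $S'\subset S$ be an open set containing $L\cap Z$, such that $L\cap S'$ is smooth. Let $g$ be a regular function on $S'$, not identically zero on $L$, with $Z\leq\dv(g)$ on $S'$. Then $L\cdot Z$ is at most the number of zeros of $g$ on $L\cap S'$, counted with multiplicity. Equality holds if $Z=\dv(g)$ on $S'$.
\end{lem}
\begin{proof}
If $\tilde L$ is the strict transform of $L$, then $L\cdot Z=\tilde L\cdot\rho^*Z$. Only points above $S'$ contribute. There $\rho^*Z\leq\dv(g\circ\rho)$, with equality in the last case, and $\tilde L$ maps isomorphically onto $L$.
\end{proof}

\begin{lem}\label{hodge}
The intersection form on the real Weil divisors of $S$ is not positive definite on any plane.
\end{lem}
\begin{proof}
The map $\rho^*$ preserves the form. By the Hodge index theorem \cite[V.1.9]{hartshorne}, valid in every characteristic, the form on the smooth connected projective surface $\tilde S$ has exactly one positive eigenvalue.
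\end{proof}

\begin{thebibliography}{99}

\bibitem{mimc}
M. Albrecht, L. Grassi, C. Rechberger, A. Roy, T. Tiessen, {\em MiMC: efficient encryption and cryptographic hashing with minimal multiplicative complexity}, ASIACRYPT 2016.

\bibitem{rescue}
A. Aly, T. Ashur, E. Ben-Sasson, S. Dhooghe, A. Szepieniec, {\em Design of symmetric-key primitives for advanced cryptographic protocols}, IACR Trans. Symmetric Cryptol. 2020, no. 3.

\bibitem{bh}
A. Brodsky, S. Hoory, {\em Simple permutations mix even better}, Random Structures Algorithms 32 (2008); arXiv:math/0411098.

\bibitem{ck}
P.-E. Caprace, M. Kassabov, {\em Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{dl}
P. Deligne, G. Lusztig, {\em Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

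\bibitem{fulton}
W. Fulton, {\em Intersection Theory}, second edition, Springer, 1998.

\bibitem{ghko}
W. Gay, W. He, N. Kocurek, R. O'Donnell, {\em Pseudorandomness properties of random reversible circuits}, arXiv:2502.07159.

\bibitem{groth}
A. Grothendieck, {\em Sur une note de Mattuck--Tate}, J. Reine Angew. Math. 200 (1958), 208--215.

\bibitem{hartshorne}
R. Hartshorne, {\em Algebraic Geometry}, Springer, 1977.

\bibitem{he}
J. He, {\em Markov chains on finite fields with deterministic jumps}, arXiv:2010.10668.

\bibitem{lptv}
T. Liu, A. Pelecanos, S. Tessaro, V. Vaikuntanathan, {\em Layout graphs, random walks and the $t$-wise independence of SPN block ciphers}, CRYPTO 2023; Cryptology ePrint Archive 2024/083.

\bibitem{ltv}
T. Liu, S. Tessaro, V. Vaikuntanathan, {\em The $t$-wise independence of substitution-permutation networks}, CRYPTO 2021; Cryptology ePrint Archive 2021/507.

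\bibitem{mumford}
D. Mumford, {\em The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem{tx}
Y. Tian, L. Xiao, {\em Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. 168 (2019).

\bibitem{wielandt}
H. Wielandt, {\em Finite Permutation Groups}, Academic Press, 1964.

\end{thebibliography}
\end{document}
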